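# Characters of groups of volume preserving homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be Fathi's simple group of volume preserving homeomorphisms with zero mass flow of a compact connected oriented manifold of dimension at least $3$. We determine all traces on $G$, without any continuity or measurability assumption. Apart from $\delta_e$, every character is obtained by integrating a character of a braid-like group over the configurations of fixed points. For the cube and the sphere, the characters are $\delta_e$ and the monomials in three functions: the volume of the fixed point set, the volume of its interior, and a version of the latter twisted by a sign. We deduce a bound on fixed point sets in ergodic actions of $G$, and the absence of non-trivial representations in separable finite von Neumann algebras.

## 1. Introduction

A **trace** on a group $\Gamma$ is a conjugation-invariant function $\varphi$ of positive type with $\varphi(e)=1$. The extreme traces are the **characters**, and they form the set $\operatorname{Char}(\Gamma)$. Each trace has the form $\tau\circ\pi$, where $\pi$ is a unitary representation generating a von Neumann algebra with a faithful normal tracial state $\tau$. Characters correspond to factors (see [BH]).

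Since Thoma's work on the infinite symmetric group [Th], complete lists of characters have been found for a number of groups, among them many linear groups (see e.g. [PT], [Be]). For groups of transformations, the guiding example is the function $g\mapsto\mu(\operatorname{Fix}g)$ attached to an invariant probability measure $\mu$. Vershik [Ve] asked to what extent such functions account for all characters.

Dudko and Medynets showed that suitably compressible actions leave room only for the obvious characters [DM1]. In the presence of invariant measures, Vershik's expectation was confirmed for the full group of the ergodic hyperfinite equivalence relation [Du] and for full groups of Cantor minimal systems [DM2]. These proofs cut the space into pieces and permute the pieces by finite groups, which cannot be done on a connected manifold. To our knowledge, the problem has remained open for the group of volume preserving homeomorphisms of any manifold of dimension at least $2$. We solve it for oriented manifolds of dimension at least $3$.

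Let $M$ be the interior of a compact connected oriented smooth manifold, possibly with empty boundary, of dimension $n\ge3$. Let $\mu$ be a probability measure on $M$ which is **good**, that is, non-atomic and positive on non-empty open sets. We write $\operatorname{Fix}^\circ g$ for the interior of $\operatorname{Fix}g$; its complement is the support $\operatorname{supp}g$.

A **cell** is an open subset homeomorphic to $\mathbf R^n$. For $U\subset M$ open, let $H(U)$ be the group of $\mu$-preserving homeomorphisms with compact support in $U$. Let $G(U)$ be the subgroup generated by the $H(V)$ for cells $V\subset U$, and put
$$G=G(M).$$
By [Fa], $G$ is simple, and for closed $M$ it is the kernel of the mass flow homomorphism. We regard $G$ as a discrete group.

Let $M^{(m)}$ be the space of $m$-tuples of distinct points of $M$.

**Definition 1.1.** Let $p,q\ge0$, $m=p+q$ and $z\in M^{(m)}$. Let $G_z$ consist of the elements of $G$ which are the identity near every $z_i$. Let $N_z$ be the normal subgroup of $G_z$ generated by the groups $G_z\cap H(V)$, where $V$ is a cell containing at most one of the points $z_i$, and none with $i>p$. We set $\Pi_{p,q}=G_z/N_z$.

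One may picture $\Pi_{p,q}$ as a group of pure braids in $M$ whose last $q$ strands are framed. Its conjugacy classes are canonically independent of $z$, so $S_p\times S_q$ acts on its traces. We call the invariant traces **symmetric**. For $g\in G$, put
$$F_{p,q}(g)=M^{(m)}\cap\big((\operatorname{Fix}g)^p\times(\operatorname{Fix}^\circ g)^q\big).$$
If $z\in F_{p,q}(g)$, we can modify $g$ in small cells around $z_1,\dots,z_p$ so as to obtain an element of $G_z$. This defines $[g]_z\in G_z/N_z$ (see Lemma 3.5 for these assertions). A trace $\psi$ on $\Pi_{p,q}$ then gives a trace on $G$,
$$\varphi_{p,q,\psi}(g)=\int_{F_{p,q}(g)}\psi([g]_z)\,d\mu^m(z).$$
For $p=q=0$, this is the constant function $1$.

**Theorem A.** *Every trace on $G$ is a countable convex combination*
$$\varphi=c\,\delta_e+\sum_{p,q\ge0}c_{p,q}\,\varphi_{p,q,\psi_{p,q}},$$
*where $\psi_{p,q}$ is a symmetric trace on $\Pi_{p,q}$.*

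*Moreover, $c$ and the functions $c_{p,q}\psi_{p,q}$ are unique, and*
$$\operatorname{Char}(G)=\{\delta_e\}\cup\{\varphi_{p,q,\psi}\mid p,q\ge0,\ \psi\in\operatorname{Char}(\Pi_{p,q})\}.$$
*Two of the characters $\varphi_{p,q,\psi}$ are equal exactly when they have the same $(p,q)$ and their $\psi$'s lie in one $S_p\times S_q$-orbit.*

For the cube and the sphere, the list can be written out. A compactly supported homeomorphism of $S^{n-1}\times\mathbf R$ has a sign: it is $+1$ if the homeomorphism is compactly isotopic to the identity, and $-1$ otherwise. If $M$ is the cube and $x\in\operatorname{Fix}^\circ g$, let $\varepsilon(g,x)$ be the sign of $g$ on $M\setminus\{x\}$. If $M$ is the sphere and $x\ne y$ lie in $\operatorname{Fix}^\circ g$, let $\varepsilon(g,x,y)$ be its sign on $M\setminus\{x,y\}$.

**Corollary B.** *Let $M=(0,1)^n$ or $M=S^n$, with normalized volume and $n\ge3$. Put*
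$$\chi_1(g)=\mu(\operatorname{Fix}g),\qquad\chi_2(g)=\mu(\operatorname{Fix}^\circ g),$$
*and, in the two cases respectively,*
$$\chi_3(g)=\int_{\operatorname{Fix}^\circ g}\varepsilon(g,x)\,d\mu(x),\qquad\chi_3(g)=\iint_{(\operatorname{Fix}^\circ g)^2}\varepsilon(g,x,y)\,d\mu(x)\,d\mu(y).$$
*The characters of $G$ are $\delta_e$ and the pairwise distinct functions $\chi_1^a\chi_2^b\chi_3^c$, for integers $a,b,c\ge0$.*

**Remark 1.2.** (i) On the cube, $\chi_3$ is negative on a Dehn twist supported close to the boundary. So it is not the fixed point function of any action, and Vershik's principle holds here only after signs are admitted.

(ii) Following a point along an isotopy from $e$ to $g$ maps $\Pi_{1,0}$ onto the quotient of $\pi_1(M)$ by its center. By Theorem A, the characters of this quotient embed in $\operatorname{Char}(G)$. An auxiliary group is therefore unavoidable in the general statement.

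(iii) We do not treat surfaces or groups of diffeomorphisms.

**Corollary C.**

*(i) For every non-trivial ergodic measure preserving action of the abstract group $G$ on a standard probability space $(Y,\nu)$, we have $\nu(\operatorname{Fix}_Yg)\le\mu(\operatorname{Fix}g)$ for all $g\in G$.*

*(ii) Every homomorphism from $G$ to the unitary group of a finite von Neumann algebra with separable predual is trivial.*

As in [Du] and [DM2], the proof of Theorem A starts from the projections onto the $G(U)$-invariant vectors. They turn out to encode a random finite subset of $M$. The main difficulty comes from fixed point sets whose boundary has positive measure. We meet it with a second family of projections, attached to sequences of balls accumulating on a Cantor set, and with a bounded factorization of the homeomorphisms fixing such a set (Proposition 3.9).

Section 2 contains a vanishing result for traces, and Section 3 the topological tools. Theorem A is proved in Section 4 and the corollaries in Section 5.

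## 2. A vanishing result for traces

Let $\pi$ be a homomorphism from a group $\Gamma$ to the unitary group of a von Neumann algebra $\mathcal M$ with a faithful normal tracial state $\tau$. For a subgroup $L$, let $P(L)\in\pi(L)''$ be the projection onto the $L$-invariant vectors. We write $E_{\mathcal B}$ for the $\tau$-preserving conditional expectation onto a subalgebra $\mathcal B$.

The next statement is a form of the double commutator trick; compare [DM1], and [Zh] for invariant random subgroups.

**Proposition 2.1.** *Let $L\subset H\subset\Gamma$ be subgroups such that every finite dimensional unitary representation of $H$ is trivial on $L$. Let $g\in\Gamma$ be such that $g^{-1}Hg$ commutes with $H$. If $y\in\mathcal M$ commutes with $\pi(H)$ and $P(L)y=0$, then $\tau(\pi(g)y)=0$.*

*Proof.* We first reduce to countable groups. Since $\tau$ is faithful and normal, $P(L)=P(L_0)$ for a countable subgroup $L_0$ of $L$.

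Given $l\in L_0$, $N\ge1$ and $\epsilon>0$, there is a finitely generated subgroup of $H$ containing $l$, all of whose $N$-dimensional unitary representations send $l$ within $\epsilon$ of the identity. Otherwise an ultralimit in $U(N)$ would give a representation of $H$ which is non-trivial on $l$. So we may replace $L$ by $L_0$, and $H$ by a countable subgroup.

Let $\mathcal B=\pi(H)''$, let $\mathcal C$ be its center, and let $w\in\mathcal C$ be the unit of its type $\mathrm{II}_1$ part. Finite dimensional representations separate the points of the finite type I algebra $\mathcal B(1-w)$. Hence $1-w\le P(L)$, and $y=wy$.

Let $x$ be the expectation of $\pi(g)w$ onto $\mathcal B'\cap\mathcal M$. Since $\tau(\pi(g)y)=\tau(xy)$, it suffices to prove that $x=0$.

Fix a symmetric probability measure $\kappa$ on $H$ with full support. In every unitary representation of $H$, the convolution powers $\kappa^{*k}$ converge strongly to the projection onto the invariant vectors. Applying this to conjugation on $L^2(\mathcal M)$ gives
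$$\|x\|_2^2=\lim_k\sum_h\kappa^{*k}(h)\,\tau\big(\pi(g^{-1}hg)\,\pi(h)^{-1}w\big).$$
As $\pi(g^{-1}hg)$ commutes with $\mathcal B$, its expectation onto $\mathcal B$ is a contraction in $\mathcal C$. The trace in the sum is therefore bounded in modulus by $\|E_{\mathcal C}(\pi(h)w)\|_2$.

The central decomposition of $\mathcal Bw$ gives
$$\|E_{\mathcal C}(\pi(h)w)\|_2^2=\int|\chi_\omega(h)|^2\,d\omega,$$
where each $\chi_\omega$ is the character of a type $\mathrm{II}_1$ factor representation $\pi_\omega$. The representation $\pi_\omega\otimes\overline{\pi_\omega}$ has no non-zero invariant vector, so $\sum_h\kappa^{*k}(h)|\chi_\omega(h)|^2\to0$. Dominated convergence and the Cauchy–Schwarz inequality give $x=0$. ∎

## 3. Some facts about volume preserving homeomorphisms

Fix a Riemannian metric on $M$. We use the following terms.

- A **ball** is the image of a closed Euclidean ball under a homeomorphism from $\mathbf R^n$ onto a cell.
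- A **chart** is an open set identified, by a measure preserving homeomorphism, with an open box in $\mathbf R^n$ carrying Lebesgue measure.
- A compact subset of a chart is **thin** if all its coordinate projections are nowhere dense.

A thin set has arbitrarily small neighbourhoods consisting of finitely many small boxes with disjoint closures. Every Borel subset of a chart is a countable union of thin sets, up to a null set. We also use the fact that a closed set of dimension at most $n-2$ does not separate a connected open set.

We quote the following results.

**Theorem 3.1.**

*(i) (Oxtoby–Ulam [OU]; see also [AP], [Fa].) If two finite good measures on a connected open set $U$ have the same mass and agree outside a compact subset, then a homeomorphism with compact support in $U$ carries one to the other. Every compact subset of a cell lies in a chart inside that cell. The manifold $M$ is a finite union of charts, and it contains a chart of full measure identified with $(0,1)^n$.*

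*(ii) (Fathi [Fa].) For a cell $V$, the group $H(V)$ is simple. It is generated by the groups $G(U_i)$, for any open cover $(U_i)$ of $V$.*

The results of this section apply in particular to an open box or an annulus with any finite good measure.

**Lemma 3.2.** *Let $V$ be open and connected, $f$ a homeomorphism with compact support in $V$, and $C\subset M$ a closed set with $V\setminus C$ connected.*

*(i) If $f$ preserves $\mu$ near $C$, then some $f'\in H(V)$ agrees with $f$ near $C$.*

*(ii) Let $O\supset f(C)$ be open. Assume that $\mu(C)<\mu(O'\setminus f(C))$ for every component $O'$ of $O\cap V$; this is automatic when $\mu(C)=0$. Then there are $f'\in H(V)$ and a homeomorphism $s$ with compact support in $O\cap V$ such that $f'=sf$ near $C$. In particular, $f'(C)\subset O$.*

*Proof.* Put $\nu=f_*\mu$ and $C'=f(C)$. For (i), apply Theorem 3.1(i) to $\nu$ and $\mu$ on $V\setminus C'$.

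For (ii), let $O_1,\dots,O_r$ be the components of $O\cap V$ which meet the compact set $C'\cap\operatorname{supp}f$. Choose compact sets $D_l\subset O_l\setminus C'$ with $\mu(D_l)>\nu(C')$. Choose a continuous function $u:M\to[0,1]$ with compact support in $\bigcup_l(O_l\setminus D_l)$, equal to $1$ near $C'\cap\operatorname{supp}f$, and with $\int u\,d\nu<\min_l\mu(D_l)$. There are constants $c_l>-1$ such that the good measure
$$\nu'=u\nu+\Big(1-u+\sum_lc_l\mathbf 1_{D_l}\Big)\mu$$
satisfies $\nu'(O_l)=\mu(O_l)$ for all $l$.

The measure $\nu'$ agrees with $\nu$ outside a compact subset of $V\setminus C'$, and with $\mu$ outside a compact subset of $\bigcup O_l$. Theorem 3.1(i) gives $s_1$, supported in the first set, carrying $\nu$ to $\nu'$. It also gives $s$, supported in the second, carrying $\nu'$ to $\mu$. Take $f'=ss_1f$. ∎

**Lemma 3.3.**

*(i) Let $(D_i)$ and $(D_i')$ be two finite families of pairwise disjoint closed cubes in a chart $V$, with $D_i'$ a translate of $D_i$. Some element of $H(V)$ maps each $D_i$ onto $D_i'$ by a translation.*

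*(ii) If $U$ is open and connected, $G(U)$ is transitive on $m$-tuples of distinct points of $U$.*

*(iii) If $Z,Y$ are balls in a connected open set $U$ and $\mu(Z)<\mu(\operatorname{int}Y)$, some element of $H(U)$ maps $Z$ into $\operatorname{int}Y$.*

*(iv) For $U$ open and $\epsilon>0$, there are a one-parameter group $(u_t)$ in $G(U)$ and a Borel set $B\subset U$ such that $\mu(U\setminus B)<\epsilon$ and $\mu(B\cap\operatorname{Fix}u_t)=0$ for all $t\ne0$.*

*Proof.* (i) Take a compactly supported diffeomorphism equal to the translations near the cubes, and apply Lemma 3.2(i).

(ii) This follows from (i), by moving one point at a time along a chain of small charts avoiding the others.

(iii) Shrink $Z$, move it to a very small subset of $\operatorname{int}Y$, and apply Lemma 3.2(ii).

(iv) Let $B$ be a finite disjoint union of round balls in a chart, filling most of $U$. In each ball, rotate the sphere of radius $r$ in a fixed plane by the angle $t\omega(r)$, where $\omega$ decreases strictly to $0$ at the boundary. ∎

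**Lemma 3.4.**

*(i) If $g\in G$ fixes $x$, and $V$ is a cell containing $x$, some element of $H(V)$ agrees with $g$ near $x$.*

*(ii) Let $K$ be thin in a chart $V$, and let $h\in H(V)$ fix $K$ pointwise. If $U\subset V$ is a finite disjoint union of open boxes containing $K$, some element of $H(U)$ agrees with $h$ near $K$.*

*Proof.* By Lemma 3.2(i), we may ignore the measure.

For (ii), let $Q$ be one of the boxes. Conjugate $h$ by a homeomorphism $V\to Q$ which is the identity near $K\cap Q$, and take the product over all boxes.

For (i), consider the germs at $x$ which fix $x$ and extend to homeomorphisms supported in arbitrarily small neighbourhoods of $x$. They form a group. It contains the orientation preserving smooth germs and, by a conjugation as in (ii), the germs of homeomorphisms which fix $x$ and have compact support in a cell.

Write $g=g_r\cdots g_1$ with $g_i\in H(V_i)$ for cells $V_i$. Factor $g_i=d_if_i$, where $d_i$ is a compactly supported diffeomorphism of $V_i$ and $f_i$ fixes $g_{i-1}\cdots g_1x$. Moving the $d_i$ to the left expresses the germ of $g$ as a product of germs of the two kinds. ∎

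We can now justify the definition of $\varphi_{p,q,\psi}$. If $z\in F_{p,q}(g)$, Lemma 3.4(i) gives a decomposition
$$g=g's_1\cdots s_p,\qquad g'\in G_z,\quad s_i\in H(V_i).\tag{1}$$
Here the $V_i$ are disjoint cells, as small as we wish, and $V_i$ contains $z_i$ and no other $z_l$. Set $[g]_z=g'N_z$.

**Lemma 3.5.** *The map $g\mapsto[g]_z$ is a well-defined homomorphism on the subgroup $\{g\mid z\in F_{p,q}(g)\}$. The bijection between the conjugacy classes of $G_z/N_z$ and of $G_{z'}/N_{z'}$ induced by an element $k\in G$ with $kz=z'$ does not depend on $k$. With these identifications, the class of $[g]_z$ is locally constant on $F_{p,q}(g)$.*

*Proof.* Two choices of $s_i$ differ from a third one, supported in a smaller cell, by elements of $N_z$. So $[g]_z$ is well defined. For two elements $g=g's$ and $h=h't$, we may take $s$ so small that it commutes with $h'$. Then $gh=g'h'st$, which gives multiplicativity.

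Suppose that $kz=z$ and $g\in G_z$. By Lemma 3.4(i), $k=k's$ with $k'\in G_z$ and $s$ supported away from $\operatorname{supp}g$. Thus $kgk^{-1}=k'gk'^{-1}$, which proves the second assertion.

Finally, if the $V_i$ are small, (1) remains valid at all $z'\in F_{p,q}(g)$ near $z$. By Lemma 3.3(ii), we can move $z$ to $z'$ by an element supported away from $\operatorname{supp}g'$. ∎

For each $z$, the function $g\mapsto\psi([g]_z)$, extended by zero, is of positive type. So $\varphi_{p,q,\psi}$ is of positive type, and it is central because $\mu$ is invariant.

Let $K\subset M$ be non-empty, compact and totally disconnected. A **cluster** at $K$ is a sequence $\mathcal Z=(Z_j)$ of pairwise disjoint balls in $M\setminus K$ whose diameters and distances to $K$ tend to $0$. Its balls form a locally finite family in $M\setminus K$. It is **full** if it accumulates at every point of $K$. Put
$$H(\mathcal Z)=\prod_jH(\operatorname{int}Z_j)\quad\text{(unrestricted product)},\qquad\mathcal Z_{\ge r}=(Z_j)_{j\ge r}.$$

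Such infinite products lie in $G$. More generally, let $(\Omega_j)$ be disjoint open sets with diameters tending to $0$, whose union is relatively compact in an open set $U$. After discarding finitely many of them, we can divide the rest into finitely many families, each relatively compact in a cell of $U$. Hence
$$\prod_{j\ge r}H(\Omega_j)\subset G(U)\quad\text{for large }r.\tag{2}$$

**Lemma 3.6.** *Let $\mathcal Z$ be a cluster at $K$.*

*(i) There is a full cluster at $K$ disjoint from $\mathcal Z$.*

*(ii) If $\mathcal Z'$ is such a cluster, there are $g\in G$ and indices $k(j)\to\infty$ with $g(Z_j)\subset\operatorname{int}Z'_{k(j)}$ for all large $j$.*

*Proof.* (i) If $U$ is a connected open neighbourhood of a point of $K$, the connected set $U\setminus K$ cannot be covered by the disjoint locally finite family $(Z_j)$. So there is a sequence of distinct points outside $K\cup\bigcup Z_j$ which approaches $K$ and accumulates at each of its points. Take small balls around them.

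(ii) Choose disjoint finite sets of indices $J_1,J_2,\dots$ such that every point of $K$ is within $1/l$ of some $Z'_k$ with $k\in J_l$. Choose $r_1<r_2<\cdots$ with
$$\sum_{j\ge r_l}\mu(Z_j)<\min_{k\in J_l}\mu(\operatorname{int}Z'_k).$$
For $r_l\le j<r_{l+1}$, let $k(j)\in J_l$ index a ball nearest to $Z_j$. Using slabs in charts, choose pairwise disjoint balls $Y_j\subset\operatorname{int}Z'_{k(j)}$ with $\mu(\operatorname{int}Y_j)>\mu(Z_j)$.

The $Z_j$ and $Y_j$ together form a cluster, and the distance from $Z_j$ to $Y_j$ tends to $0$. Join $Z_j$ to $Y_j$ by a path in $M\setminus K$ of diameter tending to $0$. This path meets finitely many other balls of the cluster, and we push it off each of them inside a thin collar. The diameters still tend to $0$, since a fixed ball meets only finitely many of the paths.

As $n\ge3$, we can make the paths smooth and pairwise disjoint. Thickening gives disjoint connected open sets $\Omega_j\supset Z_j\cup Y_j$ with diameters tending to $0$. Apply Lemma 3.3(iii) in each $\Omega_j$, and then (2). ∎

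**Lemma 3.7.**

*(i) For a cell $V$, every finite dimensional unitary representation of $H(V)$ is trivial.*

*(ii) For every cluster $\mathcal Z$, there are balls $Z'_j\subset Z_j$ such that every finite dimensional unitary representation of $H(\mathcal Z)$ is trivial on $H(\mathcal Z')$.*

*Proof.* Let $\rho$ be a representation of dimension $N$. Among $d>N^2$ pairwise commuting subgroups $\langle a_i,b_i\rangle$, one has abelian image. Otherwise, taking brackets with the $\rho(b_i)$ would show that the $\rho(a_i)$ are linearly independent. Together with the simplicity of $H(V)$, this proves (i).

For a closed cube $Q\subset\mathbf R^n$, let $\mathcal P(Q)$ be the Polish group of Lebesgue measure preserving homeomorphisms supported in $Q$. Let $Q_1\subset\operatorname{int}Q$ be another closed cube. By Theorem 3.1(ii), $\mathcal P(Q_1)$ is covered by the analytic sets consisting of the products of $k$ commutators in $\mathcal P(Q)$, for $k\ge1$.

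By the theorems of Baire and Pettis, there is $c$ such that all elements of a neighbourhood of $e$ in $\mathcal P(Q_1)$ are products of $c$ such commutators. This applies to all elements supported in a sufficiently small cube. By scaling, $c$ does not depend on $Q$.

In a chart inside $Z_j$, choose a cube $Z_j''$ having $j$ disjoint translates in that chart. Choose a cube $Z_j'\subset Z_j''$ so small that every element of $H(\operatorname{int}Z_j')$ is a product of $c$ commutators in $H(\operatorname{int}Z_j'')$.

Let $\rho$ be an $N$-dimensional unitary representation of $H(\mathcal Z)$, and let $d>N^2$. By Lemma 3.3(i), the group $H(\mathcal Z''_{\ge d})$ has $d$ pairwise commuting conjugates in $H(\mathcal Z)$, so its image is abelian. Thus $\rho$ is trivial on $H(\mathcal Z'_{\ge d})$. It is trivial on the remaining factors by (i). ∎

**Lemma 3.8.** *Let $K$ be thin in a chart $Q$, let $O\subset Q$ be an open neighbourhood of $K$, and let $f\in H(Q\setminus K)$. Then $f=a_1\cdots a_5\,b$, where $b\in H(O\setminus K)$ and each $a_j$ belongs to $H(V_j)$ for a cell $V_j\subset Q\setminus K$.*

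*Proof.* Cover $K$ by finitely many disjoint closed boxes in $O\setminus\operatorname{supp}f$. Collapse each box to a point by a map which is locally bi-Lipschitz on the complement of the boxes, and transport the measure of that complement. We may thus assume that $K=\{x_1,\dots,x_r\}$ and that $Q$ carries a finite good measure for which smooth arcs are null. Call an element of $H(Q\setminus K)$ *elementary* if it is supported in a cell of $Q\setminus K$.

Let $W$ be the interior of a smooth closed ball in $Q$, with $K\cup\operatorname{supp}f\subset W$. Choose disjoint smooth arcs $\alpha_i$ from $x_i$ to points $y_i\in Q\setminus\overline W$, each crossing $\partial W$ once and transversally. Write $\alpha=\bigcup\alpha_i$.

A diffeomorphism supported in disjoint smooth balls of $Q\setminus K$, hence in one cell, retracts $\alpha$ along itself into $O$. By Lemma 3.2(ii), some elementary $c$ satisfies $c(\alpha)\subset O$. Choose disjoint open tubular neighbourhoods $C_i$ of the $\alpha_i$, with $C_i\cap W$ connected and $c(C_i)\subset O$. Choose smooth arcs $\beta_i\subset f(C_i)$ which agree with $\alpha_i$ outside a compact subset of $W\setminus K$.

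*Claim. There are diffeomorphisms $d_1,d_2$, each compactly supported in a cell of $W\setminus K$, with $d_2d_1(\beta)=\alpha$.*

Consider the systems of disjoint arcs which enter $W$ along $\alpha$ and have free inner ends. Shrinking the arcs shows that this space is connected. It fibres over the space of configurations of $r$ points with non-zero tangent vectors, which is simply connected because $n\ge3$. So the fibres are connected, and there is an isotopy from $\beta$ to $\alpha$, which we may take stationary near $K$ and near $Q\setminus W$.

Let $\rho$ be a third system of disjoint smooth arcs, joining $K$ to $\partial W$ and meeting $\alpha\cup\beta$ only in $K$. Then $W\setminus\rho$ is a cell. If $n\ge4$, a generic isotopy does not cross $\rho$.

If $n=3$, it crosses $\rho$ finitely many times, and we use the device of [BIP, §3]. At each crossing, we leave behind a thin finger hooked around $\rho$. Its core is an arc from the moving system to $\rho$. The core is carried along by the rest of the isotopy and, by general position, avoids the other cores and the later crossing points.

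In all cases, $\beta$ is isotopic in the complement of $\rho$ to $\alpha$ with finitely many disjoint fingers attached. Isotopy extension gives $d_1$. Retracting the fingers gives $d_2$, which is supported in disjoint smooth balls of $W\setminus K$, hence in one cell. The claim is proved.

Apply Lemma 3.2(ii) first to $d_2$ and then to $d_1$. We get elementary $e_1,e_2$, supported in $W$, with $e_2e_1(\beta)\subset\bigcup C_i$. Put $f'=e_2e_1f$. The path $f^{-1}(\beta_i)$ joins $x_i$ to $y_i$, and both it and its image under $f'$ lie in $C_i$. It therefore has a connected open neighbourhood $T_i$ with $T_i\cup f'(T_i)\subset C_i$.

By Lemma 3.3(ii), some $k\in H(\bigcup T_i)$ maps each $x_i$ to $y_i$. The element $a=k^{-1}f'k$ is supported in the cell $k^{-1}W$, which misses $K$. So $a$ is elementary. The element
$$f'a^{-1}=(f'k^{-1}f'^{-1})\,k$$
is trivial near $K$ and supported in $\bigcup C_i$. Hence $b=cf'a^{-1}c^{-1}$ lies in $H(O\setminus K)$, and
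$$f=e_1^{-1}\,e_2^{-1}\,c^{-1}\,(bcb^{-1})\,(bab^{-1})\,b.\qquad∎$$

The next proof uses a splitting into alternating shells, familiar for germs at a point (see e.g. [Ma]).

**Proposition 3.9.** *Let $K$ be a non-empty thin subset of a chart $V$, and let $h\in H(V)$ fix $K$ pointwise. Then $h$ is a product of twenty elements, each belonging to $H(\mathcal Z)$ for some cluster $\mathcal Z$ at $K$ contained in $V$.*

*Proof.* We construct open sets $V=U_0\supset U_1\supset\cdots\supset K$ and elements $h_k\in H(U_k)$ equal to $h$ near $K$, with $h_0=h$. For $k\ge1$, the set $U_k$ will be a finite disjoint union of boxes of diameter less than $1/k$, each meeting $K$. We require that
$$A_k=h_kh_{k+1}^{-1}$$
be a product of five elements, each supported in the interiors of finitely many disjoint balls of $U_k\setminus K$.

Suppose that $U_k$ and $h_k$ are given. Choose $U_{k+1}$ so small that it misses the balls used for $A_{k-1}$ and their images under $h_k^{-1}$. By Lemma 3.4(ii), some $h'\in H(U_{k+1})$ equals $h$ near $K$. Apply Lemma 3.8 to $h_kh'^{-1}$ in each box of $U_k$. This gives $h_kh'^{-1}=A_kb$ with $b\in H(U_{k+1}\setminus K)$. Set $h_{k+1}=bh'$.

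Now put
$$u_j=h_{4j}h_{4j+3}^{-1}=A_{4j}A_{4j+1}A_{4j+2},\qquad v_j=h_{4j+4}^{-1}h_{4j+3}=h_{4j+4}^{-1}A_{4j+3}h_{4j+4}.$$
The balls supporting the fifteen factors of $u_j$ lie in $U_{4j}\setminus U_{4j+4}$. Those supporting the five factors of $v_j$ lie in $U_{4j+3}\setminus U_{4j+5}$. Hence $u=\prod u_j$ and $v=\prod v_j$ are products of fifteen and of five elements of the required kind.

The element $u_{r+1}$ commutes with $v_0,\dots,v_{r-1}$, and $v_r$ commutes with $h_{4r+7}$. Induction on $r$ gives
$$u_0\cdots u_r\,v_0\cdots v_{r-1}=h\,h_{4r+3}^{-1}.$$
Evaluating at any point and letting $r\to\infty$, we obtain $uv=h$. ∎

## 4. Proof of Theorem A

### 4.1. Existence of the decomposition

Let $\varphi=\tau\circ\pi$ be a trace on $G$, with $\tau$ faithful and normal on $\mathcal M=\pi(G)''$. For $U$ open, put $P_U=P(G(U))$. We have $\pi(g)P_U\pi(g)^{-1}=P_{gU}$, and the projections attached to disjoint sets commute. By Theorem 3.1(ii),
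$$P_{\bigcup U_i}=\bigwedge_iP_{U_i},\qquad\text{and hence}\qquad\tau(1-P_{\bigcup U_i})\le\sum_i\tau(1-P_{U_i}).\tag{3}$$

• *First step. We may assume that the supremum $R$ of the $P_V$, over all cells $V$, equals $1$.*

The projection $R$ is central. If $g\ne e$, choose a cell $V$ disjoint from $gV$. Lemma 3.7(i) and Proposition 2.1, with $L=H=H(V)$, give $\tau(\pi(g)(1-R))=0$. So $1-R$ contributes a multiple of $\delta_e$ to $\varphi$, and we can pass to $\mathcal MR$.

• *Second step. We have $\tau(1-P_U)\to0$ as $\mu(U)\to0$.*

For $x\in M$, let $Q_x$ be the increasing limit of $P_V$ as the neighbourhood $V$ shrinks to $x$. By Lemma 3.3(ii), the numbers $s=\tau(Q_x)$ and $t=\tau(Q_xQ_y)$, for $x\ne y$, are constants. So, for finitely supported real coefficients,
$$\Big\|\sum c_xQ_x\Big\|_2^2=(s-t)\sum c_x^2+t\Big(\sum c_x\Big)^2.$$
It follows that the average of $Q_x$ over a finite set $F$ converges, as $|F|\to\infty$, to an element $Q$ which does not depend on the choice of the sets $F$. Taking $F$ inside a cell $V$ shows that $QP_V=P_V$. Since $R=1$, we get $Q=1$, and so $s=1$.

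Fix a chart $V$ and $\epsilon>0$. We have just shown that some open cube $D\subset V$ satisfies $\tau(1-P_D)<\epsilon$. Let $U\subset V$ be open with $\mu(U)<4^{-n}\mu(D)$.

For small $\delta$, a given compact subset of $U$ is covered by open cubes of side $3\delta/2$, centered in $\delta\mathbf Z^n$ and with closures in $U$. They fall into $2^n$ families of cubes with disjoint closures. By Lemma 3.3(i), each family can be moved into $D$. Using (3) and exhausting $U$, we get $\tau(1-P_U)\le2^n\epsilon$. Since $M$ is a finite union of charts, the assertion follows.

• *Third step. The $P_U$ generate an abelian algebra $\mathcal A$. It is the algebra of bounded functions of a random finite set $X\subset M$, with $P_U=\mathbf 1_{\{X\cap U=\emptyset\}}$. Given $|X|=m$, the set $X$ consists of $m$ independent points of law $\mu$.*

Let $U'\subset U$ be open. Covering $U\setminus U'$ by an open subset of $U$ of almost the same measure, we see from (3) and the second step that $\tau(P_{U'}-P_U)\to0$ as $\mu(U\setminus U')\to0$.

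Let $\mathcal D_k$ be the set of open dyadic cubes of generation $k$ in a chart of full measure. By the preceding observation, $P_D$ is the product of the projections of the children of $D$. Moreover, $P_U$ is the limit of the products of the $P_D$ with $D\in\mathcal D_k$ and $D\subset U$. So $\mathcal A$ is abelian and generated by the $P_D$.

Regard $1-P_D$ as the event that $D$ is occupied. Lemma 3.3(i), applied to slightly smaller cubes, shows that these events are exchangeable for $D\in\mathcal D_k$. The number $N_k$ of occupied cubes increases to a limit $N$. Given $N_k$, the set of occupied cubes is uniformly distributed. For a fixed dyadic cube $D$, this gives
$$\tau(P_D)\le\lim_k\mathbf E\big[(1-\mu(D))^{N_k}\big]\le\operatorname{Prob}(N<\infty).$$
By the second step, $N$ is almost surely finite.

On the event $N=m$, the occupied cubes eventually form $m$ nested sequences. Their limits have the law of $m$ independent uniform points, since the occupied set is uniform given $N_k=m$. In particular, they are distinct and avoid the dyadic boundaries. They form the required set $X$.

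Conjugation by $\pi(g)$ acts on $\mathcal A$ through the action of $g$ on finite sets. So $|X|$ is central, and **we may assume that $|X|=m$ is constant**. If $m=0$, then $\varphi=1$. Let $m\ge1$.

For a Borel set $A\subset M^{(m)}$, let $E(A)\in\mathcal A$ be the number of orderings of $X$ which lie in $A$. Then
$$\tau(E(A))=m!\,\mu^m(A),\qquad\pi(g)E(A)\pi(g)^{-1}=E(gA).$$

• *Fourth step. For a cluster $\mathcal Z$ at $K$, put $S(\mathcal Z)=\sup_rP(H(\mathcal Z_{\ge r}))$. All full clusters at $K$ give the same projection $S_K$, and $S_K\le S(\mathcal Z)$ for every cluster $\mathcal Z$ at $K$.*

By Lemma 3.6(ii), two disjoint full clusters $\mathcal Z,\mathcal Z'$ satisfy $\tau(S(\mathcal Z))=\tau(S(\mathcal Z'))$. Comparing with a third full cluster disjoint from both, we see that $S(\mathcal Z\cup\mathcal Z')$ has the same trace. It is dominated by both projections, so $S(\mathcal Z)=S(\mathcal Z')$.

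Shrinking the balls of a full cluster does not change $S$, since the old and the new cluster are disjoint from a common full cluster. Any two full clusters can be shrunk so as to become disjoint. This proves the first assertion. The second follows by enlarging $\mathcal Z$ to a full cluster.

In particular, $\pi(g)S_K\pi(g)^{-1}=S_{gK}$. Also, $S_K\le S_{K'}$ for $K'\subset K$, as a full cluster at $K'$ can be chosen to avoid $K$. Finally, $S_K$ and $S_{K'}$ commute if $K\cap K'=\emptyset$.

Call **block** a product $\mathbf K=K_1\times\dots\times K_m$ of pairwise disjoint, totally disconnected compact sets, and write $|\mathbf K|=\bigcup K_i$. For a Borel set $A\subset\mathbf K$, the element $E(A)$ is a projection dominated by $P_{M\setminus|\mathbf K|}$. It commutes with $\pi(h)$ whenever $h$ fixes $|\mathbf K|$ pointwise, and hence with every $S_{K_i}$.

Every product of Borel sets is, up to a null set, a countable union of arbitrarily small blocks. Their factors can be taken thin in any charts containing the given sets.

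• *Fifth step. Let $\mathbf K$ be a block, with $K_i$ thin in a chart $V$ which misses the other $K_l$. If $h\in H(V)$ fixes $K_i$ pointwise, then*
$$\pi(h)E(\mathbf K)S_{K_i}=E(\mathbf K)S_{K_i}.$$

By Proposition 3.9, we may assume that $h\in H(\mathcal Z)$ for a cluster $\mathcal Z$ at $K_i$ in $V$. Each individual factor of $H(\mathcal Z)$ acts trivially on the range of $E(\mathbf K)$. So $\pi(h)$ acts trivially on the range of $E(\mathbf K)P(H(\mathcal Z_{\ge r}))$, for every $r$. Let $r\to\infty$ and use $S_{K_i}\le S(\mathcal Z)$.

• *Sixth step. If $\mathbf K'\subset\mathbf K$ are blocks, then $E(\mathbf K')S_{K_i'}=E(\mathbf K')S_{K_i}$.*

By exhaustion, we may assume that $K_i'$ is thin in a chart $V$ missing the other $K_l'$. Let $C\subset V$ be a compact neighbourhood of $K_i'$, and let $\mathcal Z$ be a full cluster at $K_i$ avoiding $|\mathbf K|$.

For large $r$, split $h\in H(\mathcal Z_{\ge r})$ as $h_1h_2$, according to whether or not the balls meet $C$. The fifth step applies to $h_1$, while $h_2\in G(M\setminus|\mathbf K'|)$ by (2). Thus $h$ acts trivially on the range of $E(\mathbf K')S_{K_i'}$, which is therefore dominated by $S_{K_i}$. Since $S_{K_i}\le S_{K_i'}$, the assertion follows.

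For $I\subset\{1,\dots,m\}$, put
$$S_I(\mathbf K)=\prod_{i\in I}S_{K_i}\prod_{j\notin I}(1-S_{K_j}).$$
By the sixth step, for every $g\in G$ there is a function $\Phi_I(g,\cdot)\in L^\infty(M^{(m)})$ such that
$$\tau\big(\pi(g)E(A)S_I(\mathbf K)\big)=m!\int_A\Phi_I(g,z)\,d\mu^m(z)$$
for every Borel subset $A$ of a block $\mathbf K$. Since $E(M^{(m)})=m!$, we have
$$\varphi(g)=\sum_I\int\Phi_I(g,z)\,d\mu^m(z).\tag{4}$$

The following properties hold for almost every $z$.

(a) We have $\Phi_I(kgk^{-1},kz)=\Phi_I(g,z)$. Moreover, $\Phi_I(g,z)$ is unchanged when $I$ and $z$ are permuted simultaneously.

(b) For given $g_1,\dots,g_r$, the matrix $(\Phi_I(g_l^{-1}g_k,z))_{k,l}$ is positive semi-definite.

(c) Let $h\in H(V)$ for a cell $V$. If $hz=z$, and $V$ contains at most one $z_i$ and none with $i\notin I$, then $\Phi_I(gh,z)=\Phi_I(g,z)$.

Properties (a) and (b) follow from the definition. For (c), shrink $V$ to a chart containing $\operatorname{supp}h$. Then use the fifth step if $V$ contains one of the points, and the inequality $E(\mathbf K)\le P_V$ if it contains none.

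From now on, let $I=\{1,\dots,p\}$ and $q=m-p$.

• *Seventh step. The function $\Phi_I(g,\cdot)$ vanishes almost everywhere outside $F_{p,q}(g)$.*

The set of $z$ with $gz_i=z_j$ for some $i\ne j$ is null. So almost every $z$ with $gz\ne z$ lies in one of countably many blocks $\mathbf K$ with $E(\mathbf K)E(g\mathbf K)=0$. For every projection $y\le E(\mathbf K)$, we then have
$$\tau(\pi(g)y)=\tau(y\pi(g)y)=0.$$
This is the usual argument with displaced spectral projections; compare [Be, Proposition 2.2].

It remains to consider blocks $\mathbf K\subset(\operatorname{Fix}g)^m$ with $K_j\subset\operatorname{supp}g$ for some $j>p$. Choose points $x_l\notin\operatorname{Fix}g$ which approach $K_j$ and accumulate at each of its points, with all the points $x_l,gx_l$ distinct. Both sequences accumulate only on $K_j$. Small balls around the $x_l$ therefore form a full cluster $\mathcal Z$ at $K_j$, disjoint from $\operatorname{Fix}g$ and from $g\mathcal Z$.

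Put $H=H(\mathcal Z)$, and let $L=H(\mathcal Z')$ be given by Lemma 3.7(ii). Then $H$ commutes with $g^{-1}Hg$. For a Borel set $A\subset\mathbf K$, the projection $y=E(A)S_I(\mathbf K)$ commutes with $\pi(H)$, because $H$ fixes $|\mathbf K|$ pointwise. Moreover, $P(L)y=0$, since $P(L)\le S_{K_j}$ and $j\notin I$. Proposition 2.1 gives $\tau(\pi(g)y)=0$.

• *Eighth step. There are $c\ge0$ and a symmetric trace $\psi$ on $\Pi_{p,q}$ such that, for every $g$, we have $\Phi_I(g,z)=c\,\psi([g]_z)$ almost everywhere on $F_{p,q}(g)$.*

Suppose first that $g\in G_z$. Choose disjoint charts $V_i\ni z_i$ on which $g$ is the identity. By (a), $\Phi_I(g,\cdot)$ is invariant under $\prod H(V_i)$. By Lemma 3.3(i) and Lebesgue's differentiation theorem, it is almost everywhere constant on $\prod V_i$. Call this constant $\psi_z(g)$.

Since $\psi_z(g)$ is locally constant in $z$, properties (a)–(c) now hold at every $z$. They show that $\psi_z$ is a function of positive type on $G_z/N_z$, that $\psi_{kz}(kgk^{-1})=\psi_z(g)$ for all $k\in G$, and that $\psi_z$ is invariant under $S_p\times S_q$. So the $\psi_z$ define a non-negative multiple $c\psi$ of a symmetric trace.

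Now let $g$ be arbitrary and $z\in F_{p,q}(g)$. Write $g=g's_1\cdots s_p$ as in (1). For almost every $z'\in F_{p,q}(g)$ near $z$, property (c) gives
$$\Phi_I(g,z')=\Phi_I(g',z')=c\,\psi([g]_{z'}).$$
This proves the assertion.

By (a), all subsets $I$ of cardinality $p$ contribute equally to (4). The last two steps therefore yield the required decomposition.

### 4.2. Uniqueness and description of the characters

The formula for $\varphi_{p,q,\psi}$ makes sense for any bounded class function $\psi$. Suppose that
$$c\,\delta_e+\sum_{p,q}\varphi_{p,q,\psi_{p,q}}=0,\tag{5}$$
where the $\psi_{p,q}$ are symmetric class functions with $\sum\|\psi_{p,q}\|_\infty<\infty$. We show that they all vanish. For fixed $m=p+q$, we argue by induction on $q$.

Let $z\in M^{(m)}$ and $g\in G_z$. Choose disjoint charts $V_i\ni z_i$ on which $g$ is the identity. Choose compact sets $K_i\subset V_i$ of positive measure, thin for $i\le p$ and cubes for $i>p$.

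For $i\le p$, take a full cluster at $K_i$ in $V_i$, and an element $s_i$ of its group which is non-trivial on every ball. Put $g_1=gs_1\cdots s_p$. Then $K_i\subset\operatorname{Fix}g_1\setminus\operatorname{Fix}^\circ g_1$ for $i\le p$, and $K_i\subset\operatorname{Fix}^\circ g_1$ for $i>p$.

For $J\subset\{1,\dots,m\}$, let $K_J=\bigcup_{i\in J}K_i$, and apply Lemma 3.3(iv) to $U=M\setminus K_J$. The sets $B\cap\operatorname{Fix}(g_1u_t)$ are pairwise disjoint up to null sets, so one of them is null. For tuples $z'$ of points of $K_J$, we have $u_t\in N_{z'}$. Evaluating (5) at this element $g_1u_t$, and letting $\epsilon\to0$, gives
$$\sum_{p',q'}\int_{F_{p',q'}(g_1)\cap K_J^{p'+q'}}\psi_{p',q'}([g_1]_{z'})\,d\mu^{p'+q'}(z')=0.$$
By inclusion–exclusion over $J$, the same identity holds when we integrate only over the tuples in $K=\bigcup K_i$ which meet every $K_i$.

Put $v=\prod\mu(K_i)$. The tuples of length $m'>m$ of this kind have measure at most $(m')^m\,v\,\mu(K)^{m'-m}$. Their total contribution is $o(v)$ as $\mu(K)\to0$.

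A tuple of length $m$ has one point in each $K_i$, and this forces $q'\le q$. By the induction hypothesis, only $(p',q')=(p,q)$ remains. Its contribution is $p!\,q!\,\psi_{p,q}([g]_z)\,v$. Hence $\psi_{p,q}=0$. Once all these functions vanish, (5) gives $c=0$.

It follows that the characters of $G$ are $\delta_e$ and the $\varphi_{p,q,\psi}$ with $\psi$ extreme among the symmetric traces.

Averaging over $S_p\times S_q$ is a continuous affine map of the traces of $\Pi_{p,q}$ onto the symmetric ones, and it does not change $\varphi_{p,q,\psi}$. So each extreme symmetric trace is the average of the orbit of a character. Conversely, distinct characters are linearly independent, and a trace dominated by a finite combination of characters is itself a combination of them. Thus distinct orbits give distinct extreme symmetric traces. ∎

## 5. The cube and the sphere, and proofs of the corollaries

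### 5.1. The annulus

A **Dehn twist** about a point rotates the concentric spheres of a round shell along a non-contractible loop in $SO(n)$. It preserves volume. We need two more facts from topology; they are used only for Corollary B.

- For $n\ge3$, the compactly supported homeomorphisms of $S^{n-1}\times\mathbf R$, modulo compactly supported isotopy, form a group of order two generated by the Dehn twist. Indeed, isotopy extension [EK] and Alexander's trick identify this group with $\pi_1(\mathrm{Top}(n))$. The latter equals $\pi_1(O(n))$, by [KS] for $n\ge5$, [FQ] for $n=4$ and [Ha] for $n=3$.
- A homeomorphism which is compactly isotopic to the identity is a product of homeomorphisms with compact support in cells [EK].

**Lemma 5.1.** *Let $A$ be a round open ball in $\mathbf R^n$ with its center removed. If $f\in H(A)$ has sign $+1$, then $f\in G(A)$.*

*Proof.* Let $\rho\subset A$ be a radius, and let $T\subset A$ be a narrow open cone around it. Both $T$ and $A\setminus\rho$ are cells. Call a compactly supported homeomorphism $F$ of $A$ *admissible* if there are $k\in G(A)$ and a homeomorphism $t$ with compact support in $T$ such that $k=Ft$ near $\rho$.

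Let $F$ be admissible, and let $f_1$ have compact support in a cell. Apply Lemma 3.2(ii) to $f_1$, with $C=k(\rho)$ and $O=f_1F(T)$. We obtain $f_1'\in G(A)$ and $s$ such that, near $\rho$,
$$f_1'k=sf_1Ft=f_1F\,t't,\qquad\text{where }t'=(f_1F)^{-1}s\,(f_1F).$$
As $t'$ has compact support in $T$, the product $f_1F$ is admissible. By induction, $f$ is admissible.

Write $k=ft$ near $\rho$. Then $t$ preserves the measure near $\rho$, so by Lemma 3.2(i) we may take $t\in H(T)$. Now $k^{-1}ft\in H(A\setminus\rho)$, and therefore $f\in G(A)$. ∎

### 5.2. Proof of Corollary B

Let $M$ be the cube. The homomorphism
$$G_z\to\{\pm1\}^q,\qquad g\mapsto(\varepsilon(g,z_j))_{j>p},$$
is trivial on $N_z$. Small Dehn twists about the points $z_j$ show that it is onto.

By Lemma 3.8, every element of $G_z$ is congruent modulo $N_z$ to a product of elements $b_j\in H(V_j\setminus\{z_j\})$, for $j>p$, where the $V_j$ are small disjoint round balls centered at the $z_j$. If all signs are $+1$, Lemma 5.1 gives $b_j\in N_z$. Hence $\Pi_{p,q}\cong\{\pm1\}^q$.

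The characters of this group correspond to the subsets of the last $q$ indices, and their orbits to the cardinality $c$ of the subset. The associated character of $G$ is $\chi_1^p\chi_2^{q-c}\chi_3^c$.

Let now $M=S^n$. The complement of $z_m$ is a chart. By the case of the cube, $\Pi_{p,0}$ is trivial. For $q\ge1$, the group $\Pi_{p,q}$ is elementary abelian, with basis the twists about $z_{p+1},\dots,z_{m-1}$.

The sign $\varepsilon(\cdot,z_i,z_j)$ takes the value $-1$ on the twist about $z_l$ exactly when $l\in\{i,j\}$. So the characters of $\Pi_{p,q}$ correspond to the subsets of even cardinality $2c$ of the last $q$ indices: one splits the subset into pairs and multiplies the signs. The associated character of $G$ is $\chi_1^p\chi_2^{q-2c}\chi_3^c$. Theorem A concludes the proof. ∎

### 5.3. Proof of Corollary C

By Theorem A, a trace with $c_{0,0}=0$ satisfies
$$|\varphi(g)|\le\mu(\operatorname{Fix}g)\quad\text{for all }g\in G.\tag{6}$$

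(i) Put $\varphi(g)=\nu(\operatorname{Fix}_Yg)$. The essential intersection of the sets $\operatorname{Fix}_Yg$ is invariant, and hence null. So some countable subgroup $\Gamma\subset G$ has almost no fixed point.

By Theorem 3.1(ii), we can enlarge $\Gamma$ to a countable group generated by infinite simple subgroups. Then $\Gamma$ has no proper subgroup of finite index, so almost all its orbits are infinite. For a symmetric probability measure $\kappa$ with support $\Gamma$, we get
$$c_{0,0}\le\lim_k\sum_g\kappa^{*k}(g)\varphi(g)=0,$$
and (6) applies.

(ii) Let $\pi$ be a non-trivial homomorphism of this kind. After cutting down by $1-P(G)$, we may assume that $\pi$ has no non-zero invariant vector. For a faithful normal tracial state $\tau$, the trace $\tau\circ\pi$ then has $c_{0,0}=0$.

Take $(u_t)$ as in Lemma 3.3(iv), with $U=M$ and $\epsilon=1/2$. By (6), $\|\pi(u_s)-\pi(u_t)\|_2\ge1$ for all $s\ne t$. This contradicts separability. ∎
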